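\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Unbounded solutions of the classical Boussinesq system]{Generic unbounded growth and infinite-time cavitation for the classical Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical Boussinesq system on the line is globally well-posed in $H^s\times H^{s+1}$, $s>1/2$, for data of positive depth. We show that its solutions are generically unbounded. For every $s>1/2$, including $s=\infty$, there is a dense $G_\delta$ set of data with the following property. Along a sequence of times tending to infinity, the maximal elevation tends to infinity, the minimal depth tends to zero, and every $H^\sigma$ norm with $\sigma>1/2$ grows at least like a stretched exponential. In particular this happens for arbitrarily small smooth data. The result answers two questions of Klein and Saut, on the growth of Sobolev norms and on lower bounds for the depth.
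\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the large time behaviour of the classical Boussinesq system
\begin{equation}\label{B}
\left\{
\begin{array}{l}
\zeta_t+u_x+(u\zeta)_x=0,\\
u_t+\zeta_x+uu_x-u_{xxt}=0,
\end{array}\right.\qquad x\in\R .
\end{equation}
It models long surface water waves, $\rho=1+\zeta$ being the depth and $u$ the horizontal velocity. It is the member $a=b=c=0$, $d=1$ of the family of Bona, Chen and Saut \cite{BCS02,BCS04}.

Schonbek \cite{Sch} built global weak solutions of positive depth by means of the entropy
\[
\int_\R\sigma_0(\rho)\,dx+\frac12|u|_{H^1}^2,\qquad \sigma_0(\rho)=\rho\ln\rho-\rho+1,
\]
which regular solutions conserve. Amick \cite{Ami} proved regularity and uniqueness for smooth data. Molinet, Talhouk and Zaiter \cite{MTZ} obtained global well-posedness in $H^s\times H^{s+1}$ for all $s>1/2$. Uniform bounds on the long wave time scale are proved in \cite{SWX,Bu}.

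The entropy controls $\zeta$ only in an Orlicz class, and the known bounds on stronger norms deteriorate with time. Klein and Saut \cite[Section 2]{KS} single out two open issues: the possible growth of the $H^s\times H^{s+1}$ norm, and a lower bound on $1+\zeta$. Their simulations led them to conjecture that Schwartz data resolve into solitary waves and radiation, which would keep the solutions bounded in $L^\infty$. They did not observe a positive lower bound for the depth.

We show that in the class where \eqref{B} is globally well-posed, the typical solution has neither bounded height nor depth bounded from below. Smoothness and smallness of the data do not prevent this.

Growth of Sobolev norms has been much studied for Schr\"odinger equations on tori \cite{CKSTT,Hani}. Generic growth is known for the integrable cubic Szeg\H o equation \cite{GG,GP}, and our final use of Baire's theorem follows \cite{Hani,GG}. We know of no earlier unbounded regular solution of \eqref{B} with positive depth.

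\subsection{Statement of the main results}
For $1/2<s\le\infty$ set
\[
\cX^s=\{(\zeta_0,u_0)\in H^s(\R)\times H^{s+1}(\R):\ 1+\zeta_0>0\}.
\]
This is an open subset of a Banach space, or of a Fr\'echet space if $s=\infty$. We use the following result of \cite{MTZ}, in the form recalled in \cite[Section 2]{KS}. Every datum in $\cX^s$ generates a unique solution in $C(\R_+;\cX^s)$, and for each $T>0$ the flow-map is continuous from $\cX^s$ into $C([0,T];\cX^s)$.

\begin{theorem}\label{main}
Let $1/2<s\le\infty$. There is a dense $G_\delta$ subset of $\cX^s$ such that, for every datum in this subset, the solution of \eqref{B} satisfies, along some sequence $T_j\to+\infty$,
\[
\max_\R\zeta(T_j,\cdot)\to+\infty,\qquad \min_\R\big(1+\zeta(T_j,\cdot)\big)\to0 .
\]
Moreover, for every $\sigma>1/2$, one has $|\zeta(T_j)|_{H^\sigma}\ge\exp(T_j^{1/300})$ for all large $j$.
\end{theorem}

The heart of the matter is a finite time statement.

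\begin{theorem}\label{block}
Let $s\ge1$ be an integer and $M\ge2$. There is a datum in $\cX^\infty$, of norm at most $1/M$ in $H^s\times H^{s+1}$, whose solution satisfies, for some $t,x_+,x_-$,
\begin{equation}\label{PM}
t>M,\qquad \rho(t,x_+)>M,\qquad \rho(t,x_-)<1/M,\qquad |x_+-x_-|<\exp(-t^{1/250}).
\end{equation}
\end{theorem}

\begin{remark}
By density, the rest state and all solitary waves are unstable in $L^\infty$ under perturbations that are arbitrarily small in $H^\infty$. No resolution into solitary waves and radiation that bounds the $L^\infty$ norm can hold in the whole of $\cX^s$. We do not settle the conjecture of \cite{KS} for Schwartz data, since our perturbations are not small in weighted norms. The exponents $1/250$ and $1/300$ are not optimal.
\end{remark}

\begin{remark}
The appendix of the first arXiv version of \cite{MTZ} states that $\rho\ge\min\rho(0,\cdot)$. This already fails when $\zeta_0=0$ and $u_0\neq0$. The global theory only needs $\rho>0$, which follows by integration along characteristics.
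\end{remark}

Let us describe the mechanism. A very short wave $(\eta,v)$, riding on a flow of depth $R(t)$ and velocity $b(t)x$, obeys to leading order
\[
\eta_t+(bx\eta)_x+Rv_x=0,\qquad v_{xt}=\eta .
\]
Thus $\eta$ is carried by the flow while $v_x$ stays in place. They exchange energy only when the flow moves by at most about one wavelength per unit time. If $b$ changes sign slowly, the exchange is adiabatic. The wave can then be stored in $\eta$ whenever the flow compresses, and in $v_x$ whenever it expands. It contracts exponentially and, its entropy being almost constant, its amplitude grows exponentially.

An incoming wave train of amplitude $\theta$ and length $T$ thus gives a gain of roughly $e^{\theta T}$, while its squared norm is roughly $\theta^2T$. We use this to produce many small and very narrow pulses (Section \ref{S5}). A tiny correction of $b$ then merges them two by two, as in the Rudin--Shapiro recursion \cite{Ru}, until the amplitude is large (Section \ref{S3}). The flow that realizes $b$ is built in Section \ref{S4}, and the two theorems are proved in Sections \ref{S6} and \ref{S7}.

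The contraction towards a point of symmetry recalls \cite{KSv} and the degenerate dispersion of \cite{JO}. We also use relative entropy \cite{Da}, normal forms \cite{Sha} with a weight on long waves as in \cite{Schn}, and an adiabatic iteration in the spirit of \cite{Be1}. The correction of $b$ is a superoscillating function in the sense of \cite{Be2}.

\section{Notations and preliminaries}
\subsection{Notations and function spaces}
We write $a\lesssim b$ for $a\le Cb$, and $a^\pm=\max(\pm a,0)$. The norms of $L^2(\R)$ and $L^\infty(\R)$ are $|\cdot|_2$ and $|\cdot|_\infty$, and $E=L^2\times H^1$. The spectrum of a function is the support of its Fourier transform. We fix a real even cutoff $\chi$ of Gevrey class $3/2$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

With $V=(\zeta,u)$ and $\cK=(1-\partial_x^2)^{-1}$, system \eqref{B} reads $V_t=\cL V+\cQ(V,V)$, where
\[
\cL V=-(u_x,\cK\zeta_x),\qquad \cQ(V,V')=-\tfrac12\partial_x\big(\zeta u'+\zeta'u,\ \cK(uu')\big).
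\]
The operator $\cL$ is skew-adjoint on $E$. Its symbol has the eigenvalues $\pm i\omega(k)$, with $\omega(k)=k/\sqrt{1+k^2}$. We call $V$ \emph{symmetric} if $\zeta$ is even and $u$ is odd. The flow preserves this property.

The \emph{residual} of a pair $\bar V=(\bar\zeta,\bar u)$ is $r=(r_1,r_2)=\bar V_t-\cL\bar V-\cQ(\bar V,\bar V)$. Writing $(\eta,v)=V-\bar V$ and $\bar\rho=1+\bar\zeta$, the relative entropy is
\[
\cH=\cH(V|\bar V)=\int_\R\bar\rho\,\sigma_0(\rho/\bar\rho)\,dx+\tfrac12|v|_{H^1}^2 .
\]

\subsection{Some preliminary estimates}
For $z>-1$ we have $\min(z^2,|z|)\lesssim\sigma_0(1+z)\le z^2$. Hence, if $\bar\rho$ lies between two positive constants,
\begin{equation}\label{split}
|\eta\mathbf 1_{|\eta|\le1}|_2^2+|\eta\mathbf 1_{|\eta|>1}|_{L^1}+|v|_{H^1}^2\lesssim\cH\lesssim|(\eta,v)|_E^2 .
\end{equation}
The next two propositions are proved in the Appendix.

\begin{proposition}\label{relent}
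Let $V$ and $\bar V$ be $C^1$ in time with values in $\cX^\infty$. If $V$ solves \eqref{B} and $\bar V$ has residual $r$, then
\begin{equation}\label{dH}
\frac{d\cH}{dt}=-\int_\R\Big(\frac{\bar\rho_x}{\bar\rho}\,\eta v+\frac12\bar u_xv^2+\frac{\eta r_1}{\bar\rho}\Big)dx-(v,r_2)_{H^1}.
\end{equation}
\end{proposition}

\begin{proposition}\label{nonres}
If $k_0+k_1+k_2=0$ then, for all choices of signs,
\[
|\omega(k_0)\pm\omega(k_1)\pm\omega(k_2)|\gtrsim\prod_{j=0}^2\min(|k_j|,1).
\]
\end{proposition}

\section{Merging of small pulses in the short wave system}\label{S3}
At very small scales \eqref{B} will reduce to
\begin{equation}\label{cell}
p_t+qp_y=q,\qquad q_t=-p .
\end{equation}
The depth is $\varrho=1-p_y$, and it satisfies $\varrho_t+(q\varrho)_y=0$ and $q_{yt}=\varrho-1$.

\begin{lemma}\label{cellwp}
Let $p,q\in C_c^\infty(\R)$ with $p_y<1$. The solution of \eqref{cell} with these data is smooth and global, keeps $p_y<1$, and vanishes wherever both data vanish. It satisfies
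\begin{equation}\label{tame}
\frac d{dt}|(p,q)|_{H^4}\lesssim|(p_y,q_y)|_\infty|(p,q)|_{H^4},\qquad
\frac d{dt}|p|_{H^4}\lesssim|q|_{H^4}(1+|p|_{H^4}).
\end{equation}
On bounded time intervals its $H^4$ norm is bounded in terms of that of the data.
\end{lemma}
\begin{proof}
The system is symmetric hyperbolic. Local existence and \eqref{tame}, at every order, follow from the usual commutator estimates. As in \cite{Ami}, the positivity of $\varrho$ gives $q_y(t)\ge-|q_y(0)|_\infty-t$. This bounds $\varrho$ from above along characteristics, and then $q_{yt}=\varrho-1$ bounds $q_y$. The global bounds follow from \eqref{tame}. Finally, at fixed $y$, we have $|p_t|+|q_t|\le(1+|p_y|)(|p|+|q|)$.
\end{proof}

We denote the flow of \eqref{cell} by $\mathcal S_\tau=(\mathcal S^1_\tau,\mathcal S^2_\tau)$. Fix an even nonnegative function $\hat\varphi\ne0$ in $C_c^\infty(]-\frac12,\frac12[)$, and set
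\[
\psi(y)=e^{3iy/2}\int e^{iky}\hat\varphi(k)\,dk,\qquad \psi_L(y)=\chi(6y/L)\psi(y),\quad L\ge20.
\]
The spectrum of $\psi$ lies in $]1,2[$. The function $\mathrm{Re}\,\psi$ has simple zeros at $\pm\pi/3$, with slopes of opposite signs.

Given $A_0,S>0$ and integers $n,J\ge1$, let $A=2^{-n/2}A_0$ and $t_0=0$. Let $t_{j+1}-t_j$ equal $\pi/4$ for $j<n$, and $S/J$ for $n\le j<n+J$. Put $T'=t_{n+J}$. We start from the train of pulses
\begin{equation}\label{train}
(p,q)=A\sum_{-2^{n+J}<d\le0}\varsigma_d\,(\mathrm{Im}\,\psi_L,\mathrm{Re}\,\psi_L)(y-dL),\qquad\varsigma_d\in\{-1,0,1\}.
\end{equation}
At each time $t_j$, $0\le j<n+J$, we replace $p$ by $p(\cdot-2^jL)$, leave $q$ unchanged, and solve \eqref{cell} until $t_{j+1}$.

\begin{proposition}\label{merge}
For every $M\ge2$ there are $A_0\in\,]0,1]$, $S$, $J$ and $C$ with the following property. For all $n\ge1$ and $L\ge20$, the $\varsigma_d$ can be chosen so that
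\begin{equation}\label{mergeb}
\sup_{[0,T']}|(p,q)|_{H^4}+\int_0^{T'}|(p,q)|_{W^{3,\infty}}\,dt\le C,
\end{equation}
and so that, for some $y_\pm\in[-3,3]$,
\[
1-p_y(T',y_+)>2M,\qquad 1-p_y(T',y_-)<1/(2M).
\]
\end{proposition}
\begin{proof}
$\bullet$ \emph{The tree.} By Lemma \ref{cellwp}, the solution remains a sum of pieces supported in $|y-dL|\le L/3$, which evolve independently. Let $(p_{j,d},q_{j,d})$ be the piece at site $d$, translated to the origin, just before the shift at time $t_j$. Then
\[
(p_{j+1,d},q_{j+1,d})=\mathcal S_{t_{j+1}-t_j}(p_{j,d-2^j},q_{j,d}).
\]
Set $P_0=\{0,\pm A\,\mathrm{Im}\,\psi_L\}$ and $Q_0=\{0,\pm A\,\mathrm{Re}\,\psi_L\}$. Let $P_{j+1}$ and $Q_{j+1}$ be the images of $P_j\times Q_j$ by the two components of $\mathcal S_{t_{j+1}-t_j}$. All these sets contain $0$, and $p_{j,d}\in P_j$, $q_{j,d}\in Q_j$.

The piece $(j,d)$ depends only on the $\varsigma_{d'}$ with $d-2^j<d'\le d$. Hence $p_{j,-2^j}$ and $q_{j,0}$ depend on disjoint sets of coefficients. By induction, \emph{any} prescribed element of $P_j$ equals $p_{j,0}$ for a suitable choice of the $\varsigma_d$, and likewise for $Q_j$. It thus suffices to prove \eqref{mergeb} for every choice, and to find a good element of $P_{n+J}$.

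$\bullet$ \emph{The first $n$ steps.} Let $a_j$ be the largest $H^4$ norm in $P_j\cup Q_j$. By \eqref{tame}, $a_{j+1}\le\sqrt2\,a_j(1+Ca_j)$ as long as $a_j$ is small. So, for $A_0$ small,
\[
a_j\lesssim2^{(j-n)/2}A_0\qquad(j\le n),
\]
and the same bound holds during the step that starts at $t_j$. For $(p,q)\in P_j\times Q_j$, Duhamel's formula gives
\[
\mathcal S_{\pi/4}(p,q)=2^{-1/2}(p+q,\ q-p)+O_{H^3}(a_j^2).
\]
Take $p=0$ in the first step, and choose the signs so that the two terms add up in the following ones. For $1\le j\le n$ and each sign, both $P_j$ and $Q_j$ then contain an element within distance $\epsilon_j$ in $H^3$ of $\pm2^{(j-2)/2}A\,\mathrm{Re}\,\psi_L$, where $\epsilon_1\lesssim a_0^2$ and $\epsilon_{j+1}\le\sqrt2\epsilon_j+Ca_j^2$. Summation gives $\epsilon_n\lesssim A_0^2$. Thus $Q_n$ contains
\[
q_*=\tfrac12A_0\,\mathrm{Re}\,\psi_L+O_{H^3}(A_0^2).
\]
We fix $A_0$ so small that $q_*$ has zeros $y_\pm\in[-3,3]$ with $\mp q_*'(y_\pm)\ge c_0>0$, uniformly in $n$ and $L$. We then fix $S$ with $e^{c_0S}>4M$.

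$\bullet$ \emph{The last $J$ steps.} With $\tau=S/J$, define $p^0=0$, $q^0=q_*$ and
\[
q^{i+1}=\mathcal S^2_\tau(0,q^i)\in Q_{n+i+1},\qquad p^{i+1}=\mathcal S^1_\tau(p^i,q^i)\in P_{n+i+1}.
\]
By \eqref{tame}, the first component of the solution issued from $(0,q^i)$ is $O(\tau)$ in $H^4$ on $[0,\tau]$. Hence $q^i=q_*+O_{H^4}(S^2/J)$.

Now concatenate the solutions issued from the pairs $(p^i,q^i)$. This gives functions $\tilde p,\tilde q$ on $[0,S]$, with $\tilde p$ continuous in time and $\tilde p_t+\tilde q\tilde p_y=\tilde q$. During step $i$ we have $|\tilde q-q^i|_{H^4}\le\tau\sup|\tilde p|_{H^4}$. For $J$ large, \eqref{tame} and a continuity argument yield
\[
|\tilde p|_{H^4}\le C(S),\qquad |\tilde q-q_*|_{H^4}\le C(S)/J .
\]
Therefore $p^J=\tilde p(S)$ is within $C(S)/J$ in $H^3$ of $\hat p(S)$, where $\hat p_t+q_*\hat p_y=q_*$ and $\hat p(0)=0$. Since $q_*(y_\pm)=0$, we have $1-\hat p_y(S,y_\pm)=e^{-Sq_*'(y_\pm)}$. So $p^J$ has the required values once $J$ is large, independently of $n$ and $L$.

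By Lemma \ref{cellwp}, all pieces stay bounded in $H^4$ during these $J$ steps, uniformly in $n$ and $L$. Together with the bound on $a_j$, this controls the integral in \eqref{mergeb}. The $H^4$ norm of \eqref{train} is $O(2^{J/2})$, so \eqref{tame} controls the supremum.
\end{proof}

\section{Construction and stability of the background flow}\label{S4}
From now until Section \ref{S7}, $s$ and $M$ are fixed, and $A_0,S,J$ are given by Proposition \ref{merge}. Constants may depend on them, and on the number of derivatives in an estimate. They never depend on $m$, a large odd integer in terms of which we set
\[
\theta=m^{-200},\quad\epsilon=m^{-196},\quad\delta=m^{-20},\quad\xi=e^m,\quad N=12s+10 .
\]
We apply Proposition \ref{merge} with $L=\theta^{-2}$ and $n=\lceil6\log_2(1/\theta)\rceil$. Then $A\le\theta^3$ and $T'\lesssim\ln m$. The accumulated shift
\[
D_*(t)=L\sum_{j<n+J,\ t_j\le t}2^j
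\]
vanishes for $t<0$ and is $O(\theta^{-8})$.

\subsection{The prescribed strain}
Let
\[
b_0(t)=\theta\sin^m(m^{-4}t),
\]
let $B_0$ be its primitive of mean zero, and let $R_0=e^{-B_0}$. The frequencies of the trigonometric polynomial $B_0$ have modulus in $[m^{-4},m^{-3}]$, and the moduli of its coefficients add up to at most $\epsilon$. Define $T$ and $G$ by
\begin{equation}\label{TG}
\int_{-T}^0b_0^-\,dt=24sm,\qquad G(t)=\exp\Big(-\frac12\int_{\min(t,0)}^0b_0^-\Big).
\end{equation}
Thus $G(-T)=\xi^{-12s}$. By Wallis' formula the mean of $b_0^-$ is of order $\theta m^{-1/2}$, so $T$ is of order $m^{403/2}$.

We use the weight
\[
W(k,\tau)=\xi^{\,2N\max(|\tau|,|\omega(k)|)^{1/2}},
\]
which is submultiplicative because $|\omega|$ is subadditive. The functions $g(t)=\int e^{i\tau t}d\mu(\tau)$ with $|g|_{\cA_0}=\int W(0,\tau)\,d|\mu|<\infty$ form a Banach algebra, and $|B_0|_{\cA_0}\lesssim\epsilon$. Since $\chi$ is Gevrey and $(2Nm)^2\le T$, the functions $\chi(t/T)$ and $(1+t/T)\chi(t/T)$ satisfy
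\begin{equation}\label{chi}
\int W(0,\tau)(1+T|\tau|)\,d|\mu|\lesssim1 .
\end{equation}

On a half-line, the step function $D_*$ can be imitated by a function of very low frequency, which is large at later times. The proof is in the Appendix.

\begin{lemma}\label{super}
There are a real function $D$ and a set $\Sigma\subset[-1,T']$ of measure at most $m^{-1/7}$ such that $|D|_{\cA_0}+|\dot D|_\infty\le\xi^{1/2}$ and
\[
|D|\lesssim\theta^{-8}\ \text{ on }\ ]-\infty,T'],\qquad |D-D_*|\le\theta^4\ \text{ on }\ ]-\infty,T']\setminus\Sigma .
\]
\end{lemma}

The strain and the depth that we want at $x=0$ are
\begin{equation}\label{bR}
b=b_0+\dot D/\xi,\qquad R=\exp(-B_0-D/\xi),\qquad\text{so that }\dot R=-bR .
\end{equation}

\subsection{A small flow with prescribed trace}
\begin{proposition}\label{back}
There is a real symmetric $\bar V\in C^1([-T,T];\cX^\infty)$, with residual $r$, such that the following hold on $[-T,T]$.
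\begin{enumerate}
\item[(i)] For every $j$, $|\bar V|_{W^{j,\infty}}\lesssim\epsilon$, $|\bar V|_{H^j}\lesssim\epsilon T^{1/2}$ and $|r|_{H^j}\lesssim\xi^{-N}$.
\item[(ii)] $|\bar\rho(t,0)-R(t)|+|\bar u_x(t,0)-b(t)|\lesssim\xi^{-N}$.
\item[(iii)] $|\bar V-V^f|_{W^{1,\infty}}\lesssim\epsilon\delta^{1/2}$, where $V^f=(\zeta^f,u^f)$ is a real solution of $V_t=\cL V$ whose spatial Fourier transform is a measure of mass $O(\epsilon)$ carried by $\delta\le|k|\le1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathsf d(k,\tau)=\min_\pm|\tau\pm\omega(k)|$ and $\mathcal R=\{|k|\ge\delta,\ \mathsf d\le\delta^5\}$. Let $\mathsf n=1$ on $\mathcal R$ and $\mathsf n=1/\delta$ elsewhere. We work in the Banach space $\cA$ of functions $F=\int e^{i(kx+\tau t)}d\mu(k,\tau)$, where $\mu$ is a $\mathbb C^2$-valued measure on $[-1,1]\times\R$, with norm $|F|_\cA=\int W\mathsf n\,d|\mu|$. We write $\Pi$ for the restriction to $|k|\le1$.

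$\bullet$ \emph{Linear estimates.} For $|\tau|\le1/2$ put $\kappa=\tau/\sqrt{1-\tau^2}$ and
\[
\cF[e^{i\tau t}]=e^{i\tau t}\big(\cos\kappa x,\ -i\sqrt{1-\tau^2}\sin\kappa x\big).
\]
Put $\cF[e^{i\tau t}]=0$ for $|\tau|>1/2$, and extend $\cF$ linearly to $\cA_0$. Then $\cF[g]$ is a symmetric solution of $V_t=\cL V$. Its first component at $x=0$ is the part of $g$ with $|\tau|\le1/2$. Note that $W(\pm\kappa,\tau)=W(0,\tau)$. Define also
\[
\mathcal IF=\chi(t/T)\int_{-T}^te^{(t-t')\cL}F(t')\,dt',\qquad \mathcal JF=\mathcal IF-\cF[(\mathcal IF)_1(\cdot,0)] .
\]
For a plane wave $F$ of amplitude one and frequency $(k,\tau)$, $|k|\le1$, we claim that
\begin{equation}\label{lin}
|\mathcal IF|_\cA+|\mathcal JF|_\cA\lesssim W(k,\tau)\times
\begin{cases}
\delta^{-6}&\text{if }\mathsf d(k,\tau)\ge\delta^5/2,\\
T/\delta&\text{in all cases},\\
T&\text{if }|k|\ge4\delta .
\end{cases}
\end{equation}
We may assume that $\cL F=i\omega_*F$ with $\omega_*=\pm\omega(k)$. The time integral is then
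\[
\frac{e^{i\tau t}-e^{i\omega_*(t+T)-i\tau T}}{i(\tau-\omega_*)}
=(t+T)e^{-i\tau T}\int_0^1e^{i(\omega_*+\alpha(\tau-\omega_*))(t+T)}\,d\alpha .
\]
All the frequencies that occur here have weight at most $W(k,\tau)$. With \eqref{chi} and $\mathsf n\le1/\delta$, the first expression gives the bound $\delta^{-6}$ when $|\tau-\omega_*|\ge\delta^5/2$, and the second gives $T/\delta$.

Since $\delta^{-6}\le T$, it remains to consider $|k|\ge4\delta$ and $|\tau-\omega_*|<\delta^5/2$. Use the second expression. The frequencies of the cutoff of modulus at most $\delta^5/2$ produce only points of $\mathcal R$, both in $\mathcal IF$ and in $\mathcal JF$. By \eqref{chi} the others have weighted mass $O((T\delta^5)^{-1})=O(\delta)$. This proves \eqref{lin}.

$\bullet$ \emph{Bilinear estimate.} We claim that
\begin{equation}\label{bil}
|\mathcal I\Pi\cQ(F,F')|_\cA+|\mathcal J\Pi\cQ(F,F')|_\cA\lesssim\delta T\,|F|_\cA|F'|_\cA .
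\end{equation}
It suffices to treat two plane waves. Let $(k,\tau)$ be the sum of their frequencies, and recall that the symbol of $\cQ$ is $O(|k|)$.

If one of the two frequencies lies outside $\mathcal R$, we gain a factor $\delta$ from $\mathsf n$, while $|k|$ times the best bound in \eqref{lin} is $O(T)W$. Suppose that both lie in $\mathcal R$. If $\mathsf d(k,\tau)\ge\delta^5/2$, we use $\delta^{-6}\le\delta T$. Otherwise Proposition \ref{nonres} gives $\delta^2|k|\lesssim\delta^5$, so that $|k|T/\delta\lesssim\delta^2T$. This proves \eqref{bil}.

$\bullet$ \emph{Fixed point.} Let $Z=\chi(t/T)(R-1)$. In $\cA_0$ we have $Z=-\chi(t/T)B_0+O(\epsilon^2)$. By \eqref{chi}, the part of $\chi(t/T)B_0$ with $|\tau|<\delta$ has norm $O(\epsilon/(T\delta))$. Hence $|\cF[Z]|_\cA\lesssim\epsilon$. Since $\epsilon\delta T\lesssim m^{-14}$, the equation
\[
\bar V=\cF[Z]+\mathcal J\Pi\cQ(\bar V,\bar V)
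\]
has a real symmetric solution, obtained by contraction, with
\[
|\bar V|_\cA\lesssim\epsilon,\qquad|\bar V-\cF[Z]|_\cA\lesssim m^{-14}\epsilon .
\]
This gives the first bound in (i). It also gives (iii), with $V^f$ the part of $\cF[Z]$ where $|k|\ge\delta$.

$\bullet$ \emph{Energy, residual and trace.} On $[-T,T]$ we have
\[
\bar V_t=\cL\bar V+\Pi\cQ(\bar V,\bar V),\qquad \bar V(-T)=\cF[g](-T),
\]
where $g=Z-(\mathcal I\Pi\cQ(\bar V,\bar V))_1(\cdot,0)$. The function $g$ is supported in $[-2T,2T]$ and $|g|_{\cA_0}\lesssim\epsilon$. By Plancherel's theorem, $|\bar V(-T)|_2\lesssim|g|_2\lesssim\epsilon T^{1/2}$.

The linear equation $U_t=\cL U+\Pi\cQ(\bar V,U)$ is an ordinary differential equation for $\hat U$, both in the measures on $[-1,1]$ and in $L^2([-1,1])$. Hence $\bar V$ is $C^1$ with values in $L^2$, and its spectrum lies in $[-1,1]$.

In $r=-(1-\Pi)\cQ(\bar V,\bar V)$, one factor has $|k|>1/2$, where $W\ge\xi^N$. Thus $|r|_{H^j}\lesssim\xi^{-N}|\bar V|_2$. The entropy of $\bar V$ is comparable to $|\bar V|_2^2$, and its derivative is $\int r_1\ln\bar\rho+(r_2,\bar u)_{H^1}$. Gronwall's lemma gives $|\bar V|_2\lesssim\epsilon T^{1/2}\le1$, which completes (i).

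Finally, $Z-\bar\zeta(\cdot,0)$ is the part of $g$ with $|\tau|>1/2$. It is $O(\xi^{-N})$ together with its derivative. At $x=0$ we have $\bar\rho_t+\bar\rho\bar u_x=r_1$, so (ii) follows from \eqref{bR}.
\end{proof}

\subsection{Stability in relative entropy}
A direct use of Gronwall's lemma in \eqref{dH} would lose a factor $e^{C\epsilon T}$, which is larger than any power of $\xi$. The absence of resonances reduces the loss to a power of $m$.

\begin{proposition}\label{stab}
Let $V\in C([-T,T];\cX^\infty)$ solve \eqref{B}, and set $h=\cH(V|\bar V)^{1/2}$. If $h(-T)\le\xi^{-1}$, then $h(t)\le\theta^{-2}(h(-T)+\xi^{-N})$ on $[-T,T]$.
\end{proposition}
\begin{proof}
By continuity we may assume $h\le\theta$. Let $z=(\eta,v)$, and let $z_0$ and $z_1$ be its parts of frequencies $|k|\le\delta$ and $\delta<|k|\le1/\delta$. By \eqref{split} and Bernstein's inequality, $|z_0|_E+|z_1|_E\lesssim h$. We have
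\[
z_t-\cL z=-\partial_x\big(\bar\zeta v+\bar u\eta+\eta v,\ \cK(\bar uv+v^2/2)\big)-r .
\]
The same argument therefore gives
\begin{equation}\label{z01}
|\partial_tz_0-\cL z_0|_E\lesssim\delta\epsilon h+\xi^{-N},\qquad
|\partial_tz_1-\cL z_1|_E\lesssim\delta^{-1}\epsilon h+\xi^{-N}.
\end{equation}
Let $\mathcal T(z)=-\int(\zeta^f_x\eta v+\frac12u^f_xv^2)\,dx$. By \eqref{dH}, \eqref{split} and Proposition \ref{back},
\[
\dot\cH=\mathcal T(z)+O(\epsilon\delta^{1/2}h^2+\xi^{-N}h).
\]
If a factor in $\mathcal T(z)$ has frequency above $1/\delta$, then a factor $v$ has frequency above $1/\delta-1$. That part of $v$ is $O(\delta h)$ in $L^2$ and $O(h)$ in $H^1$. Using \eqref{split} again, we get
\[
\mathcal T(z)=\mathcal T(z_1)+O(\epsilon h|z_0|_E+\epsilon\delta h^2).
\]

Decompose $V^f$ and $z_1$ along the eigenvectors of the symbol of $\cL$. Then $\mathcal T(z_1)$ is a finite sum of integrals over $k_0+k_1+k_2=0$. Each has a bounded symbol and involves one measure of mass $O(\epsilon)$ and two functions of $L^2$ norm $O(h)$. All three frequencies have modulus at least $\delta$.

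Let $\mathcal B$ be obtained by dividing each symbol by the sum of the three corresponding eigenvalues. By Proposition \ref{nonres}, these sums have modulus $\gtrsim\delta^3$. With \eqref{z01}, this gives
\[
|\mathcal B|\lesssim\epsilon\delta^{-3}h^2,\qquad
\dot{\mathcal B}=\mathcal T(z_1)+O(\epsilon^2\delta^{-4}h^2+\xi^{-N}h).
\]
The functional $\mathcal E=\cH-\mathcal B+\delta^{-1}|z_0|_E^2$ is comparable to $h^2+\delta^{-1}|z_0|_E^2$. Since $\cL$ is skew-adjoint on $E$ and $\epsilon\delta^{-4}\le\delta^{1/2}$, we obtain
\[
\dot{\mathcal E}\lesssim\epsilon\delta^{1/2}\mathcal E+\delta^{-1/2}\xi^{-N}\mathcal E^{1/2}.
\]
As $\epsilon\delta^{1/2}T\lesssim m^{-4}$, we conclude that $h(t)\lesssim\delta^{-1/2}(h(-T)+T\xi^{-N})$.
\end{proof}

\section{Adiabatic amplification of short waves}\label{S5}
Let $\psi_*(y)=A\sum_d\varsigma_d\psi(y-dL)$, with the coefficients of Proposition \ref{merge}, and let $\beta_0=\xi b_0$. We construct a linear wave that grows like $G(t)$ and ends up close to the train \eqref{train}.

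\begin{proposition}\label{adia}
There is a smooth real pair $(p,q)$ on $[-T,0]\times\R$ such that $(\sqrt{R_0}\,p,q)=(\mathrm{Im}\,\psi_*,\mathrm{Re}\,\psi_*)$ at $t=0$ and, for every $j$,
\begin{gather}
|(p,q)|_{H^j}\lesssim G,\qquad|(p,q)|_{W^{j,\infty}}\lesssim\theta^3G,\label{ad1}\\
|p_t+\beta_0p_y-q|_{H^2}+|q_t+R_0p|_{H^2}\lesssim\theta^3G.\label{ad2}
\end{gather}
At $t=-T$, its $H^2$ norm on $\{|y-24sm\xi|\ge\xi/2\}$ is $O(\theta^3G(-T))$.
\end{proposition}
\begin{proof}
For $1\le k\le2$ and $g=\sqrt{R_0}$, consider the Hermitian matrix
\[
H(t,k)=\begin{pmatrix}\beta_0k&g\\ g&0\end{pmatrix}.
\]
Its eigenvalues are $E_\pm=\beta_0k/2\pm\lambda$, where $\lambda=(\beta_0^2k^2/4+g^2)^{1/2}$ is comparable to $1+|\beta_0|$. The eigenvectors are $e_+=(\cos\vartheta,\sin\vartheta)$ and $e_-=(-\sin\vartheta,\cos\vartheta)$, where $\cot2\vartheta=\beta_0k/(2g)$ and $0<\vartheta<\pi/2$.

Write $a=\mathcal O(\Lambda)$ if $|\partial_t^i\partial_k^ja|\lesssim m^{-3i}\Lambda$ for all fixed $i,j$. We have
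\[
|\partial_t^i\beta_0|\lesssim m^{-3i}\xi\theta\,|\sin(m^{-4}t)|^{m-i}.
\]
Distinguish the cases where $|\sin(m^{-4}t)|$ is larger or smaller than $1/e$, and use $\xi=e^m$. This shows that $\beta_0=\mathcal O(\lambda)$. Since $g=\mathcal O(1)$, it follows that
\[
\vartheta=\mathcal O(1),\qquad 1/\lambda=\mathcal O(1/\lambda),\qquad
E_-+k\beta_0^-=-\frac{g^2}{\lambda+|\beta_0|k/2}.
\]
The last function is bounded together with its $k$-derivatives.

Define $\gamma_0=0$ and
\[
\gamma_{j+1}=\frac i{2\lambda}\big(\dot\gamma_j-(1+\gamma_j^2)\dot\vartheta\big).
\]
By induction, $\gamma_{j+1}-\gamma_j=\mathcal O(m^{-3(j+1)}/\lambda)$. Put $\gamma=\gamma_{200}$ and
\[
\Phi=\int_0^t(E_--i\gamma\dot\vartheta)\,dt',\qquad\Psi=\sqrt2\,e^{-i\Phi}(e_-+\gamma e_+).
\]
As $\dot e_+=\dot\vartheta e_-$ and $\dot e_-=-\dot\vartheta e_+$, a direct computation gives
\begin{equation}\label{adres}
i\dot\Psi-H\Psi=2\sqrt2\,e^{-i\Phi}\lambda(\gamma_{201}-\gamma_{200})\,e_+=O(\theta^3|\Psi|).
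\end{equation}
At $t=0$, $\beta_0$ and $g-g(0)$ vanish to order $m$, so $\gamma=0$ and $\Psi=(-1,1)$. Since $H$ is Hermitian and $\theta^3T\le1$, \eqref{adres} shows that $|\Psi|$ and $|e^{-i\Phi}|$ are bounded. When $b_0>0$, the first components of $e_-$ and of $\gamma e_+$ are $O(1/\lambda)$. When $b_0<0$, the same is true of the second components. Hence
\begin{equation}\label{pol}
b_0^+|\Psi_1|+b_0^-|\Psi_2|\lesssim1/\xi .
\end{equation}

Writing $\psi_*=\int e^{iky}\hat\psi_*\,dk$, we define
\[
(g\,p,\,q)=G(t)\,\mathrm{Re}\int e^{iky}(i\Psi_1,\Psi_2)\,\hat\psi_*(k)\,dk .
\]
It has the required value at $t=0$. Since $|\psi_*|_2\lesssim2^{J/2}$, the first bound in \eqref{ad1} follows from Plancherel's theorem. We have $\dot G=\frac12b_0^-G$ and $\dot g=-\frac12b_0g$. So the multipliers of $g(p_t+\beta_0p_y-q)/G$ and $(q_t+R_0p)/G$ are, respectively,
\[
(i\dot\Psi-H\Psi)_1+\tfrac i2b_0^+\Psi_1,\qquad -i(i\dot\Psi-H\Psi)_2+\tfrac12b_0^-\Psi_2 .
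\]
Thus \eqref{ad2} follows from \eqref{adres} and \eqref{pol}.

Finally, let $y_c(t)=\int_t^0\beta_0^-$, so that $y_c(-T)=24sm\xi$. The $k$-derivatives of $\Phi-ky_c$ are $O(T)$. By integration by parts, the contribution of the pulse $d$ and each of its derivatives is, for every $j$,
\[
O\big(AG\,(1+|y-y_c-dL|/T)^{-j}\big).
\]
Since $L\ge T$, summation over $d$ gives the second bound in \eqref{ad1}. Since $|d|L\lesssim\theta^{-8}$, we also get the last assertion.
\end{proof}

\section{Proof of Theorem \ref{block}}\label{S6}
We shift time so that the data are given at $t=-T$.

\subsection{The approximate short wave}
Let $(p^\circ,q^\circ)$ be the pair of Proposition \ref{adia} for $t<0$, and that of Proposition \ref{merge} for $0\le t\le T'$. Set $\beta=\xi b=\beta_0+\dot D$ and
\[
p^*(t,y)=p^\circ\big(t,\,y-D(t)+D_*(t)\big),\qquad q^*=q^\circ,\qquad w^*=(p^*,q^*).
\]
The jumps of $D_*$ compensate the shifts of $p^\circ$. Hence $w^*$ is continuous in time, except at $t=0$. There it has a jump of size $O(\epsilon)$ in $H^2$, because $R_0=1+O(\epsilon)$ and $\psi-\psi_L$ is smaller than any power of $1/L$. By \eqref{mergeb} and \eqref{ad1},
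\begin{equation}\label{wstar}
|w^*|_{H^4}\lesssim G,\qquad\int_{-T}^{T'}|w^*|_{W^{3,\infty}}\,dt\lesssim1 .
\end{equation}
Consider the defect
\[
\mathcal D=\big(p^*_t+(\beta+q^*)p^*_y-q^*,\ \ q^*_t+Rp^*\big).
\]
For $t>0$ its components are
\[
\big(q^\circ(\cdot-D+D_*)-q^\circ\big)(1-p^*_y)+\beta_0p^*_y\qquad\text{and}\qquad Rp^*-p^\circ .
\]
On $[0,T']$ we have $|\beta_0|\le\xi(m^{-4}T')^m\le\epsilon$ and $R=1+O(\epsilon)$. The error due to the translation is $O(\min(|D-D_*|,1)G)$ in $H^2$. For $t<0$ we use \eqref{ad1}, \eqref{ad2} and $R-R_0=O(\xi^{-1/2})$ instead. Lemma \ref{super} then gives
\begin{equation}\label{defect}
|\mathcal D|_{H^2}\lesssim\theta^3G\ \text{ on }[-T,-1],\qquad\int_{-1}^{T'}|\mathcal D|_{H^2}\,dt\lesssim m^{-1/7}.
\end{equation}

\subsection{The data and the equations near the origin}
Let $x_0=\xi^{-10}$ and $x_1=\xi^{-24s}x_0$. For $x>0$ we use the variable $y=\xi\ln(x/x_1)$, in which $x_0$ corresponds to $y=24sm\xi$. For a symmetric $V=\bar V+(\eta,v)$, define $(p,q)$ by
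\begin{equation}\label{pq}
\ell:=-\int_0^x\eta=\frac{Rx}\xi\,p,\qquad v=\frac x\xi\,q .
\end{equation}
In particular,
\begin{equation}\label{rho}
\rho=\bar\rho-R\,(p_y+p/\xi).
\end{equation}
We choose the symmetric datum $V(-T)$ for which
\[
(p,q)(-T)=\chi(y/\xi-24sm)\,w^*(-T).
\]
The perturbation $(\eta,v)(-T)$ is smooth and supported in $e^{-2}x_0\le|x|\le e^2x_0$. Since $\partial_x=(\xi/x)\partial_y$ and $dx=x\,dy/\xi$, \eqref{ad1} gives
\[
|(\eta,v)(-T)|_{H^s\times H^{s+1}}\lesssim\xi^{11s}G(-T)=\xi^{-s},\qquad|(\eta,v)(-T)|_E\lesssim\xi^{-5}G(-T).
\]
As $\epsilon T^{1/2}\to0$, the datum $V(-T)$ belongs to $\cX^\infty$ and tends to $0$ in $H^s\times H^{s+1}$ as $m\to\infty$. Let $V$ be the corresponding global smooth solution. By Proposition \ref{stab},
\begin{equation}\label{hsmall}
\cH(V|\bar V)^{1/2}\le\xi^{-4}G(-T)\qquad\text{on }[-T,T].
\end{equation}

Write $\langle f\rangle=\frac1x\int_0^xf$. By symmetry and the identity $\partial_x^2\cK=\cK-1$,
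\[
\ell_t+u\ell_x=\bar\rho v+x\langle r_1\rangle,\qquad v_t=-\ell-x\langle F\rangle,
\]
where
\[
F=\cK(\eta+\bar uv+v^2/2)-\bar uv-v^2/2+\partial_xr_2 .
\]
Using \eqref{pq} and $\dot R=-bR$, these equations become
\begin{equation}\label{exact}
\left\{
\begin{array}{l}
p_t+(\beta+q+f_1)p_y=(1+f_2)q-(q+f_1)p/\xi+f_3,\\
q_t=-Rp+f_4,
\end{array}\right.
\end{equation}
with
\[
f_1=\xi\Big(\frac{\bar u}x-b\Big),\quad f_2=\frac{\bar\rho}R-1,\quad f_3=\frac\xi R\langle r_1\rangle,\quad f_4=-\xi\langle F\rangle .
\]

We study \eqref{exact} on the shrinking interval $I(t)=[Y_-(t),Y_+(t)]$, where
\[
Y_\pm(t)=\pm\Big(\xi+\int_t^{T'}(\beta^\mp+C_*)\,dt'\Big).
\]
The constant $C_*$ is chosen below. By \eqref{TG} and Lemma \ref{super}, $Y_+\le(24sm+2)\xi$ and $|I|\lesssim m^2\xi$. In particular $x\le e^2x_0$ on $I(t)$.

The functions $\bar u/x$ and $\bar\rho$ are even and have bounded derivatives. Proposition \ref{back} (ii) therefore gives
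\begin{equation}\label{f12}
|(f_1,f_2)|_{W^{3,\infty}(I)}\lesssim\xi(x_0^2+\xi^{-N})\le\xi^{-1}.
\end{equation}
By \eqref{split} and \eqref{hsmall}, $|F|_{H^1}+|r_1|_{H^1}\lesssim\xi^{-4}G(-T)$. Moreover $\xi\partial_y\langle f\rangle=f-\langle f\rangle$ and $\xi\partial_yf=xf_x$, so that $|\langle f\rangle|_{H^2(I)}\lesssim|I|^{1/2}|f|_{H^1(\R)}$. Hence
\begin{equation}\label{f34}
|(f_3,f_4)|_{H^2(I)}\lesssim\xi^{-2}G(-T)\le\xi^{-2}G(t).
\end{equation}

\subsection{The error estimate}
Let $(\tilde p,\tilde q)=(p,q)-w^*$ and
\[
\cN(t)^2=\sum_{j=0}^2\int_{I(t)}\big(R\,|\partial_y^j\tilde p|^2+|\partial_y^j\tilde q|^2\big)\,dy .
\]
The last assertion of Proposition \ref{adia} gives $\cN(-T)\lesssim\theta^3G(-T)$. As long as $\cN\le1$, we have $|q+f_1|\le C_*$ on $I(t)$ for some $C_*$ independent of $m$. This fixes $C_*$. From \eqref{exact},
\begin{align*}
\tilde p_t+(\beta+q+f_1)\tilde p_y&=\tilde q-(\tilde q+f_1)p^*_y+f_2q-(q+f_1)p/\xi+f_3-\mathcal D_1,\\
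\tilde q_t&=-R\tilde p+f_4-\mathcal D_2 .
\end{align*}

We differentiate up to twice in $y$ and compute $\frac d{dt}\cN^2$. The boundary terms are nonpositive, because both $0$ and $\beta+q+f_1$ lie between $\dot Y_+$ and $\dot Y_-$. The terms $\tilde q$ and $-R\tilde p$ cancel. The large coefficient $\beta$ does not depend on $y$, so it enters only the boundary terms. The derivative of $R$ contributes at most $b^-\cN^2$.

The commutators and the term $\tilde qp^*_y$ are estimated with $H^2(I)\subset W^{1,\infty}(I)$. Using \eqref{wstar}, \eqref{f12} and \eqref{f34}, we obtain
\begin{equation}\label{dN}
\dot\cN\le\Big(\frac12b^-+C|w^*|_{W^{3,\infty}}+C\cN+\frac C\xi\Big)\cN+C|\mathcal D|_{H^2}+\frac{CG}\xi .
\end{equation}

The main growth rate in \eqref{dN} is that of $G$, since $|b-b_0|\le\xi^{-1/2}$. On $[-T,-1]$ we thus get, from \eqref{ad1} and \eqref{defect},
\[
\frac d{dt}\frac\cN G\lesssim(\theta^3+\cN)\frac\cN G+\theta^3 .
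\]
As $\theta^3T^2\to0$, a continuity argument gives $\cN\lesssim\theta^3TG$ there. On $[-1,T']$ we use \eqref{dN} again, with \eqref{wstar}, \eqref{defect} and the $O(\epsilon)$ jump at $t=0$. Since $m^{-1/7}T'\to0$, we find $\cN\lesssim m^{-1/7}$ up to time $T'$.

Now $I(T')=[-\xi,\xi]$. By \eqref{rho} and the Sobolev embedding,
\[
\rho(T')=1-p^*_y(T')+o(1)\qquad\text{uniformly on }I(T'),\text{ as }m\to\infty .
\]
The points $y_\pm+D(T')-D_*(T')$ belong to $I(T')$. Let $x_\pm$ be the corresponding values of $x$. By Proposition \ref{merge}, for $m$ large,
\[
\rho(T',x_+)>M,\qquad\rho(T',x_-)<1/M,\qquad|x_+-x_-|\le ex_1<e^{-m}.
\]
The elapsed time $t=T+T'$ satisfies $M<t\le m^{202}$, so $e^{-m}<\exp(-t^{1/250})$. This proves Theorem \ref{block}.\qed

\section{Generic unbounded solutions}\label{S7}
We now prove Theorem \ref{main}. For an integer $M\ge2$, let $\mathcal O_M\subset\cX^s$ be the set of data whose solution satisfies \eqref{PM} for some $t,x_+,x_-$. It is open by continuity of the flow-map. Let us show that it is dense.

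Take $V_0\in\cX^\infty$; such data are dense in $\cX^s$. Take also an integer $s'$ and $M'\ge M$. Let $U_0$ be given by Theorem \ref{block} for $(s',M')$, with corresponding $t,x_\pm$. Denote by $V$ and $U$ the solutions issued from $V_0$ and $U_0$, and set
\[
\bar V^a=V+U(\cdot,\cdot-a).
\]
On $[0,t]$, both trajectories are compact in $H^2\times H^3$ and have depth bounded from below. So, for $a$ large, the depth of $\bar V^a$ is bounded from below uniformly in $a$. Its residual $-2\cQ(V,U(\cdot,\cdot-a))$ tends to $0$ in $C([0,t];H^1\times H^1)$ as $a\to\infty$.

Let $V^a$ be the solution with datum $\bar V^a(0)$, and $\cH=\cH(V^a|\bar V^a)$. By \eqref{split} and \eqref{dH}, $\dot\cH\le C\cH+o(1)$ as long as $\cH\le1$. Hence $\cH(t)\to0$, and the depth of $V^a(t,\cdot+a)$ converges in $L^1_{loc}$ to that of $U(t)$.

For $U$, the strict inequalities \eqref{PM} hold for all pairs of points in two small intervals around $x_\pm$. They therefore hold for $V^a$ at some pair of points when $a$ is large. Thus $\bar V^a(0)\in\mathcal O_M$. Its distance to $V_0$ in $H^{s'}\times H^{s'+1}$ is at most $1/M'$. As $s'$ and $M'$ are arbitrary, $\mathcal O_M$ is dense, also when $s=\infty$.

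By Baire's theorem, $\bigcap_M\mathcal O_M$ is a dense $G_\delta$ subset of $\cX^s$. For a datum in this set, let $T_j$ be a time given by \eqref{PM} with $M=j$. The two limits in Theorem \ref{main} follow at once. If $\sigma>1/2$, then $H^\sigma$ embeds into the H\"older space $C^\alpha$ with $\alpha=\min(\sigma-\frac12,\frac12)$. Hence
\[
|\zeta(T_j)|_{H^\sigma}\gtrsim|x_+-x_-|^{-\alpha}\ge\exp(\alpha T_j^{1/250}),
\]
which completes the proof.\qed

\section{Appendix}
\subsection{Proof of Proposition \ref{relent}}
We have $\bar\rho\sigma_0(\rho/\bar\rho)=\rho\ln(\rho/\bar\rho)-\eta$. The derivative of its integral is
\[
\int\rho_t\ln\frac\rho{\bar\rho}-\int\frac{\eta\bar\rho_t}{\bar\rho}
=\int u\Big(\eta_x-\frac{\eta\bar\rho_x}{\bar\rho}\Big)+\int\eta\Big(\bar u_x+\frac{\bar u\bar\rho_x-r_1}{\bar\rho}\Big),
\]
which equals $-\int\eta\,(v_x+(v\bar\rho_x+r_1)/\bar\rho)$. Next, $v_t=-\partial_x\cK(\eta+\bar uv+v^2/2)-r_2$ gives
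\[
\frac12\frac d{dt}|v|_{H^1}^2=\int\Big(\eta v_x-\frac12\bar u_xv^2\Big)-(v,r_2)_{H^1}.
\]
Adding the two identities yields \eqref{dH}.\qed

\subsection{Proof of Proposition \ref{nonres}}
The three numbers $|k_j|$ are of the form $a,b,a+b$. Since $\omega$ is odd and increasing, and concave on $\R_+$, the left-hand side is at least
\[
\omega(a)+\omega(b)-\omega(a+b)=\int_0^a\!\!\int_0^b\frac{3(k+k')}{(1+(k+k')^2)^{5/2}}\,dk'\,dk .
\]
It suffices to restrict the integral to $k\le\min(a,1)$ and $k'\le\min(b,1)$.\qed

\subsection{Proof of Lemma \ref{super}}
The function $\Xi(t)=2(\sin t/t)^2$ is the Fourier transform of a positive measure of mass $2$ on $[-2,2]$. It increases from $0$ to $2$ on $[-\pi,0]$, and is at most $2/\pi^2$ on $]-\infty,-\pi]$. Let $t_*\in\,]-\pi,0[$ satisfy $\Xi(t_*)=1$. Set
\[
e(t)=\Xi\big(t_*+(t-T')/m\big),\qquad\phi(t)=\arccos e(t)\quad(t\le T').
\]
On $[-1,T'[$ the function $\phi$ decreases, and $|\dot\phi|$ is comparable to $(m(T'-t))^{-1/2}$. For $t\le-1$ we have $\phi(t)\ge\phi(-1)$. So there is an even $2\pi$-periodic step function $f$ with $f(\phi(t))=D_*(t)$ for all $t\le T'$. It is $O(\theta^{-8})$, and its jumps are at the points $\pm\phi(t_j)$.

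Convolve $f$ with an even mollifier supported in $[-m^{-2/3},m^{-2/3}]$. Then truncate the Fourier series at order $m^{3/4}$, and call the result $\sum_jc_j\cos j\phi$. For every integer $i\ge2$, the truncation error is $O(\theta^{-8}m^{2i/3}m^{3(1-i)/4})$. It is less than $\theta^4$ for a suitable fixed $i$. With $\mathsf T_j$ the Chebyshev polynomials, define for all $t\in\R$
\[
D(t)=\sum_{j\le m^{3/4}}c_j\,\mathsf T_j(e(t)).
\]
For $t\le T'$ we have $|D|\lesssim\theta^{-8}$, and $|D-D_*|\le\theta^4$ unless $\phi(t)$ is within $m^{-2/3}$ of a jump. There are $O(\ln m)$ jumps. The exceptional times therefore lie in $[-1,T']$ and have measure $O(m^{-1/6}(\ln m)^{3/2})$.

Finally, the spectrum of $D$ lies in $|\tau|\le2m^{-1/4}$, where $W(0,\tau)\le\exp(3Nm^{7/8})$. By the recursion $\mathsf T_{j+1}=2e\mathsf T_j-\mathsf T_{j-1}$, the Fourier transform of $\mathsf T_j(e)$ has mass at most $5^j$. Since $|c_j|\lesssim\theta^{-8}$, we get $|D|_{\cA_0}+|\dot D|_\infty\le\exp(Cm^{7/8})\le\xi^{1/2}$.\qed

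\end{document}
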